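\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathptmx,microtype,hyperref}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[nameinlink,capitalise]{cleveref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\P}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal backtracking on random formulas]
{Large deviations and the optimal size of backtracking trees for random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smallest backtracking (DPLL, or tree-like resolution)
refutation of a random $k$-CNF with $n$ variables and $\Delta n$ clauses.
Beame et al.\ (2002) show that branching in a fixed order takes
$\exp(\Theta(n/\Delta^{1/(k-2)}))$ steps.
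We show that this is not optimal, and that the optimal exponent is smaller
by a factor of order $\log\Delta$.
In particular, random 3-CNFs have tree-like refutations of polynomial size
exactly when the number of clauses is at least of order $n^2/\log^2n$.
The previous upper bound, even for general resolution, required order
$n^2/\log n$ clauses.
The saving comes from branching on rare variables, both values of which
cause unusually long cascades of unit propagation.
Among rules guided by the clauses of length two, we find the exact constant
in the exponent. It is twice a large deviation rate for subcritical
bootstrap percolation.
\end{abstract}

\maketitle

\section{Introduction}
\label{S_intro}

Backtracking search with unit propagation was introduced by Davis, Putnam,
Logemann and Loveland \cite{DP60,DLL62}, and is known as DPLL.
Random formulas have been a central test case for it since Chv\'atal and
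Szemer\'edi \cite{CS88} proved that, at constant density, all their resolution
refutations are exponentially long.
As the density grows, refutation becomes easier. This paper determines how
quickly, for the best possible backtracking search.

Fix $k\ge3$. Let $F$ be the random $k$-CNF on $n$ variables in which each of the
$2^k\binom nk$ possible clauses occurs an independent Poisson number of times,
with mean $p$. We write
\begin{equation}\label{E_p}
p=\frac{(k-2)!}{2n\vartheta^{k-2}},\qquad L=\log(n/\vartheta),
\qquad \log n\log\log n\ll\vartheta\le n/K .
\end{equation}
Here $K$ is a sufficiently large constant, depending on $k$, and on $\eps$ in
statements that involve one. Condition \eqref{E_p} is in force unless we say
otherwise. The expected number of clauses is
\[
m=\Delta n\sim\frac{2^{k-1}}{k(k-1)}\,\frac{n^{k-1}}{\vartheta^{k-2}},
\]
so $\vartheta=\Theta(n/\Delta^{1/(k-2)})$ and $L=\Theta(\log\Delta)$.
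Large constant densities are included.

A partial assignment $\sigma$ leaves a {\it residual formula,} obtained by
deleting the satisfied clauses and the false literals.
{\it Unit propagation} repeatedly makes true the literal in a residual clause of
length one. If this produces an empty clause, there is a {\it conflict,}
and the search backtracks.
If it ends without a conflict, a {\it branching rule} selects an unassigned
variable, and both of its values are explored in turn.
We call this a {\it decision}.
The {\it depth} of the resulting search tree is the largest number of
decisions on a branch.

Let $T(F)$ be the least number of clauses in a tree-like resolution
refutation of $F$. A search tree with $N$ leaves, all of them conflicts,
gives $T(F)\le(2n+2)N$ (see Appendix \ref{A_convert}).
Lower bounds for $T(F)$ therefore apply to every branching rule.
The known upper bound is due to Beame, Karp, Pitassi and Saks, and the known
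lower bound to Ben-Sasson and Galesi.

\begin{thm}[\cite{BKPS02,BG03}]\label{T_known}
Fix $\eps>0$, and suppose that $\vartheta\ge\log^2n$. With high probability,
\[
\Omega(\vartheta e^{-\eps L})\le\log T(F)\le O(\vartheta).
\]
\end{thm}

The upper bound comes from branching on the variables in a fixed order, and for
this rule it is tight \cite{BKPS02}. It yields refutations of polynomial size
once $m$ is of order $n^{k-1}/\log^{k-2}n$.
As far as we know, it has not been improved, even for general resolution
(see the discussion in \cite{MT14}).
Our first result improves it, and closes the gap in Theorem \ref{T_known}.

\begin{thm}\label{T_order}
Suppose that $\vartheta\ge\log^2n$. With high probability,
\[
\log T(F)=\Theta\Big(\frac{\vartheta}{\log(n/\vartheta)}\Big)
=\Theta\Big(\frac{n}{\Delta^{1/(k-2)}\log\Delta}\Big),
\]
where the implied constants depend only on $k$.
\end{thm}

The upper bound is attained by a simple rule, which runs in polynomial time at
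each node. Recall that the {\it implication graph} of a 2-CNF has the literals
as vertices, and arcs $\bar u\to v$ and $\bar v\to u$ for each clause $u\vee v$.
Let $R(a)$ be the set of literals reachable from $a$, including $a$ itself.
The literal $a$ is {\it failed} if $R(a)$ contains a complementary pair.

\begin{defn}
Let $B_\sigma$ be the set of residual clauses of length two under $\sigma$.
The {\it score} of a literal $a$ is $\infty$ if $a$ is failed in $B_\sigma$,
and $|R(a)|$ otherwise.
The {\it lookahead rule} selects an unassigned variable that maximizes
the smaller of the scores of its two literals.
More generally, a branching rule is {\it binary} if its choice is a function of
the pairs $(\sigma,B_\sigma)$ at the decisions of the current branch, the
present one included. No limit is placed on its running time.
\end{defn}

For binary rules we obtain the exact exponent. Put
\begin{equation}\label{E_kappa}
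I(\lambda)=\lambda-1-\log\lambda,\qquad
\kappa=\int_0^1I(x^{k-2})\,dx=\frac{(k-2)^2}{k-1}.
\end{equation}

\begin{thm}\label{T_sharp}
Fix $\eps>0$.
\begin{enumerate}
\item[(i)] With high probability, the lookahead rule refutes $F$ with a tree
of depth at most $(2\kappa+\eps)\vartheta/L$.
\item[(ii)] Suppose that $\vartheta\ll n$. For any binary rule, with high
probability, its search tree on $F$ has at least
$2^{(2\kappa-\eps)\vartheta/L}$ leaves.
\end{enumerate}
\end{thm}

For instance, when $k=3$ and $\Delta\to\infty$ within the range \eqref{E_p},
the lookahead tree has
\[
2^{(2/3+o(1))\,n/(\Delta\log\Delta)}
\]
leaves, and no binary rule improves on the constant $2/3$.
We do not know if a rule that inspects the longer clauses can do so.
For such rules, we prove only the lower bound in Theorem \ref{T_order}.
That bound follows the established route through expansion and width
\cite{CS88,BW01,BG03}, with the expansion tuned to $1+1/L$.
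The main new contribution is Theorem \ref{T_sharp}, which shows that the
logarithm lost along this route is really present.

Except for Theorem \ref{T_sharp}(ii), our results also hold for formulas with
exactly $m$ random clauses. Such a formula can be sandwiched, with high
probability, between two Poisson formulas whose parameters are
$(1\pm o(1))\vartheta$. Adding clauses cannot increase the size, width or
space needed for a refutation, and our proof of Theorem \ref{T_sharp}(i)
applies to every $k$-CNF containing $F$.

\subsection{Heuristics}\label{S_heuristics}

Suppose that $t=x\vartheta$ variables have been assigned.
Each possible 2-clause on the other variables then occurs a Poisson number of
times, with mean $p\binom t{k-2}$. By \eqref{E_p}, making one more literal true
creates approximately a Poisson number of unit clauses, with mean $x^{k-2}$.
This is also the offspring law in the exploration of $r$-neighbor bootstrap
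percolation on the random graph, with $r=k-1$.
Cascades are typically short while $x<1$. A fixed order of branching thus needs
order $\vartheta$ decisions to reach the critical time, soon after which the
2-clauses become contradictory.

Our starting point is the analysis of atypical cascades by Angel and Kolesnik
\cite{AK21}. They assign a Poisson large deviation cost to each step of the
exploration, and minimize the total cost over trajectories.
With $o(\vartheta)$ seeds, the cheapest way to survive is for each step to
produce just one successor, at cost $I(x^{r-1})$.
Reaching the critical time then costs $\kappa\vartheta$. (In their notation,
$\kappa=-\xi(0,1)$.)
The freedom to choose a seed is worth $L$, and from this they deduce that
a contagious set needs at least $(1-o(1))\kappa\vartheta/L$ seeds.

We apply this balance of cost and choice to branching variables.
A refutation has to deal with both values of a variable, so the budget $L$ is
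shared between two cascades. At time $x\vartheta$, we can expect many variables
for which both cascades have length close to $L/(2I(x^{k-2}))$, and few that do
better. The number of decisions on a branch should then be
\[
\vartheta\int_0^1\frac{2I(x^{k-2})}{L}\,dx=\frac{2\kappa\vartheta}{L}.
\]
The idea of repeatedly seeding unusually large subcritical clusters
also appears in the construction of small contagious sets by Feige, Krivelevich
and Reichman \cite{FKR17}.

A search tree has exponentially many branches, each chosen by inspecting the
formula, and all of them must be short.
We handle this by asking for slightly shorter cascades. These are so plentiful
that a union bound over all partial assignments of size $O(\vartheta)$
succeeds. The proofs below use the rate function directly, and do not rely on
the theorems in \cite{AK21,FKR17}.

\subsection{Motivation}

Solvers that try out both values of a variable before branching are known
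to perform particularly well on unsatisfiable random formulas
\cite{LA97,HM09}. The rules analyzed in \cite{BKPS02}, and by methods of
statistical physics in \cite{CM01}, do not look ahead, and have exponents of
order $\vartheta$. Our results show that looking ahead changes the order of the
exponent, and that no backtracking search improves it further.
Algorithms not based on resolution are another matter. Spectral methods, for
example, refute random 3-CNFs with order $n^{3/2}$ clauses in polynomial
time \cite{FO07}.

\subsection{An application}

The {\it width} of $F$ is the least $w$ such that $F$ has a resolution
refutation whose clauses have at most $w$ literals. Its {\it clause space} is
the least number of clauses that must be held in memory at once during a
refutation. In both cases the refutation need not be tree-like.
Lower bounds for these measures on dense random formulas appear in
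\cite{BG03,A04}. We find their order, and also the threshold for tree-like
refutations of polynomial size.

\begin{corollary}\label{C_main}
The following hold with high probability.
\begin{enumerate}
\item[(i)] The width and the clause space of $F$ are both
$\Theta(\vartheta/L)$.
\item[(ii)] Let $m_*=n^{k-1}/(\log n)^{2k-4}$.
If $m=\Omega(m_*)$, with no upper restriction on $m$, then the lookahead rule
refutes $F$ in polynomial time.
If $m\ll m_*$ in \eqref{E_p}, then $T(F)=n^{\omega(1)}$.
\end{enumerate}
\end{corollary}

The deduction is given in Appendix \ref{A_cor}.

\section{Proof of Theorem \ref{T_sharp}}
\label{S_sharp}

\subsection{Upper bound}\label{S_upper}

Fix $\delta\in(0,1/20)$. We take $K$, and hence $L$, large in terms of $k$ and
$\delta$. For $x>0$, let
\[
\lambda(x)=(1-2\delta)\min\{x,1\}^{k-2},\qquad
h(x)=I(\lambda(x)),\qquad
\ell(x)=\Big\lfloor\frac{(1-\delta)L}{2h(x)}\Big\rfloor .
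\]
The function $h$ is non-increasing, and $h\ge I(1-2\delta)\ge2\delta^2$.
Also, $h(x)=O_\delta(\log L)$ for $x\ge\delta/L$. For such $x$ it follows that
\begin{equation}\label{E_ell}
1\le\frac{(1-2\delta)L}{2h(x)}\le\ell(x)\le L/\delta^2 .
\end{equation}
Put $t_*=\lceil4\vartheta\rceil$.

\begin{lem}\label{L_uniform}
With high probability, the following hold for all partial assignments $\sigma$.
\begin{enumerate}
\item[(a)] If $\sigma$ assigns $x\vartheta$ variables, where
$\delta/L\le x\le4$, then some unassigned variable has both scores at least
$\ell(x)$.
\item[(b)] If $\sigma$ assigns $t_*$ variables, then $B_\sigma$ is
unsatisfiable.
\end{enumerate}
\end{lem}

\begin{proof}
There are at most $(2en/t_*)^{t_*}\le e^{5\vartheta L}$ assignments to consider.
It is therefore enough to bound the probability of failure, for a fixed
$\sigma$, by $e^{-6\vartheta L}$.

Let $\sigma$ assign $t=x\vartheta$ variables. The 2-clauses on the other
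variables arise from disjoint sets of $k$-clauses. Their multiplicities in the
residual formula are thus independent and Poisson, with mean
\begin{equation}\label{E_mu}
\mu=p\binom t{k-2}\ge(1-\delta)\frac{x^{k-2}}{2n}.
\end{equation}
The inequality holds for large $n$, since $t\ge\delta\vartheta/L\to\infty$.

For (a), write $\lambda,h,\ell$ for the values at $x$.
We perform $\lfloor\delta n/(4\ell)\rfloor$ trials. Each removes at most $2\ell$
variables from a {\it pool,} which at first contains all unassigned variables.
Since $t\le\delta n/2$, the pool always has at least $(1-\delta)n$ members.
In a trial, we remove a variable $z$ from the pool, and run a search from the
literal $z$ and then one from $\bar z$.

A search processes the literals it has found one at a time, beginning with its
root. To process $a$, reveal all copies of clauses $\bar a\vee b$ such that the
variable of $b$ is in the pool. Their number is Poisson, with mean at least
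$2\mu(1-\delta)n\ge\lambda$. Thin them so that the mean is exactly $\lambda$.
The retained literals $b$ are then independent and uniform over the literals
of the pool. Go through them in random order, declaring each to be found and
removing its variable from the pool. The search succeeds, and stops, as soon as
it has found $\ell$ literals, counting the root. It fails if it first runs out
of literals to process, or retains a literal whose variable has just been
removed.

A variable leaves the pool before either of its literals is processed, so no
2-clause is examined twice. Each search therefore follows a fresh
Galton--Watson tree with Poisson offspring of mean $\lambda$.
Given the offspring numbers, the probability of a repeated variable is at most
$\ell^2/((1-\delta)n)\le1/2$, by \eqref{E_ell} and $L\le\log n$.
The tree has exactly $\ell$ vertices with probability
\[
\frac{e^{-\lambda\ell}(\lambda\ell)^{\ell-1}}{\ell!}
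\ge\frac{e^{-\ell h}}{e\,\ell^{3/2}},
\]
where we have used $\ell!\le e\,\ell^{\ell+1/2}e^{-\ell}$ and $\lambda\le1$.
Hence, given all previous trials, both searches of a trial succeed with
probability at least
\[
\frac{e^{-2\ell h}}{4e^2\ell^3}\ge\frac{e^{-(1-\delta)L}}{30\ell^3}.
\]
In that case both scores of $z$ are at least $\ell$.
There are at least $\delta n/(8\ell)$ trials, and $ne^{-L}=\vartheta$.
By \eqref{E_ell}, the probability that no trial succeeds is at most
\[
\exp\Big(-\frac{\delta\vartheta e^{\delta L}}{240\ell^4}\Big)
\le e^{-6\vartheta L}.
\]

For (b), we have $\mu\ge2(1-\delta)/n$ by \eqref{E_mu}.
An assignment to the remaining variables falsifies
$\binom{n-t_*}2\ge(1-\delta)n^2/2$ of the possible 2-clauses.
So $B_\sigma$ is satisfiable with probability at most
$2^ne^{-(1-\delta)^2n}\le e^{-n/5}$.
This is less than $e^{-6\vartheta L}$, as $\vartheta L=nLe^{-L}$.
\end{proof}

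Suppose that (a) and (b) hold for $F$. They then hold for every $k$-CNF
containing $F$. We bound the number of decisions on an arbitrary branch of the
lookahead tree. By the {\it time} of a decision we mean the number of variables
assigned just before it.

A decision at time $t\ge t_*$ is the last on its branch.
Indeed, let $\sigma$ be the current assignment, and $\sigma'$ its restriction to
$t_*$ variables. There are no unit or empty clauses under $\sigma$, so every
clause of $B_{\sigma'}$ is either satisfied by $\sigma$ or in $B_\sigma$.
By (b), $B_\sigma$ is unsatisfiable.
An unsatisfiable 2-CNF has a variable with both literals failed \cite{APT79}.
The rule selects such a variable, and both values lead to a conflict.

At most $1+\delta\vartheta/L$ decisions are made before time
$\delta\vartheta/L$. To count the others, let $x_j=(1+\delta)^j\delta/L$.
Unless it meets a conflict, propagation from a literal $a$ makes all of
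$R(a)$ true. So, by (a), a decision at time $x\vartheta$, with $x_j\le x\le4$
and $j\ge0$, either ends the branch or advances the time by at least
$\ell(x_j)$. The number of decisions with $x\in[x_j,x_{j+1})$ and $x\le4$ is
thus at most
\[
1+\frac{\delta x_j\vartheta}{\ell(x_j)}
\le1+\frac{2(1+\delta)}{1-2\delta}\,\frac\vartheta L
\int_{x_{j-1}}^{x_j}h(x)\,dx .
\]
Here we have used \eqref{E_ell}, the monotonicity of $h$, and
$\delta x_j=(1+\delta)(x_j-x_{j-1})$.
Only $O_\delta(\log L)$ indices $j\ge0$ have $x_j\le4$, and
$\log L\ll\vartheta/L$ by \eqref{E_p}.
Since $I((1-2\delta)\lambda)\le I(\lambda)-\log(1-2\delta)$ and $I(1)=0$,
\eqref{E_kappa} gives
\[
\int_0^4h(x)\,dx\le\kappa-4\log(1-2\delta).
\]
Summing over $j$, the depth is at most $(2\kappa+O(\delta))\vartheta/L$.
No branch ends in a satisfying assignment, since it would have an
initial segment of length $t_*$ that contradicts (b).
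Taking $\delta$ small proves Theorem \ref{T_sharp}(i).

\subsection{Lower bound}\label{S_lower}

Now $L\to\infty$. We follow a random branch of the search tree, and show that
it involves many fair coin tosses. We need some facts about subcritical
2-CNFs, whose proof is deferred to Appendix \ref{A_ordinary}.

\begin{lem}\label{L_ordinary}
Fix $\lambda\in(0,1)$ and $\delta>0$. Let $G$ be a 2-CNF on $n$ variables, whose
clauses have independent Poisson multiplicities with mean
$\mu\le\lambda/(2n)$. Call a variable $z$ {\em ordinary} if neither of its
literals is failed, and
\[
|R(z)|+|R(\bar z)|\le(1+\delta)L/I(\lambda).
\]
With high probability:
\begin{enumerate}
\item[(a)] only $o(\vartheta)$ literals are reachable from the literals of
variables that are not ordinary;
\item[(b)] at most $\log n$ literals are failed, and $|R(a)|\le\log^2n$ for
all $a$.
\end{enumerate}
\end{lem}

Fix a binary rule and a large integer $J$, and put $\delta=1/J$.
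For $0\le j<J$, let $t_j=\lfloor j\delta\vartheta\rfloor$ and
$\lambda_j=(j\delta)^{k-2}$.

\smallskip\noindent{\it The random branch.}
We make literals $a_1,a_2,\ldots$ true one at a time, with unit clauses taken
in some fixed order. A decision literal, together with the literals propagated
before the next decision, is called its {\it cascade}.

After setting $a_t$, reveal the $k$-clauses that consist of $\bar a_t$, of
$k-3$ literals among $\bar a_1,\ldots,\bar a_{t-1}$, and of two literals $u,v$
on unassigned variables. Let $H_t^*$ be the resulting multiset of 2-clauses
$u\vee v$. None of these $k$-clauses has been examined before.
Given the past, each 2-clause on unassigned variables therefore has an
independent Poisson multiplicity in $H_t^*$, with mean $p\binom{t-1}{k-3}$.
Every residual clause of length at most two comes from some $H_s^*$ with
$s\le t$. Hence the revealed clauses determine both the propagation and the
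choices of the rule.

Let $H_1',H_2',\ldots$ be auxiliary 2-CNFs on all $n$ variables, independent of
each other and of $F$, where the multiplicities in $H_t'$ are independent and
Poisson with mean $p\binom{t-1}{k-3}$.
Form $H_t$ by adding to $H_t^*$ the clauses of $H_t'$ that involve an assigned
variable. If the branch has ended, put $H_t=H_t'$. Let
\[
G_t=H_1\cup\cdots\cup H_t .
\]

When the rule selects a variable at time $t$, we choose its value as follows.
If exactly one of its literals is failed in $G_t$, we make the other one true.
Otherwise we use the next toss in an independent sequence of fair coins.

Given the coins and the past, $H_t$ has the law of $H_t'$.
Thus the $H_t$ are independent, and the entire sequence $(H_t)$ is independent
of the coins. Moreover, the branch is a function of $(H_t)$ and the coins.
The multiplicities in $G_t$ have mean $p\binom t{k-2}$, which for $t\le t_j$ is
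at most $\lambda_j/(2n)$. So Lemma \ref{L_ordinary} applies to $G_{t_j}$, with
$\lambda=\lambda_j$, for each $1\le j<J$.

A clause of $H_s^*$ has both variables unassigned when it appears. If one of
its literals is later made false, then the clause is satisfied or falsified
before the next decision. This has two consequences.
First, if $a_s$ is in the cascade of $a$, then $a_s$ is reachable from $a$
in $G_{s-1}$. Second, if setting $a_s$ causes a conflict, then $a$ is failed in
$G_{s-1}$.

\smallskip\noindent{\it The branch survives.}
We claim that, with high probability, there is no conflict up to time
$t_{J-1}$. The formula $G_{t_{J-1}}$ is subcritical, and so is satisfiable with
high probability \cite{CR92,G96}. In that case no variable has both literals
failed, and so each decision literal is not failed when it is chosen.
It remains to check that it does not become failed during its own cascade.

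Add the clauses of each $H_s$ one at a time. Each is uniformly random, and the
current decision literal $a$ is determined before it is drawn.
Suppose that $a$ is not failed, and becomes so when $u\vee v$ is added.
Then, after interchanging $u$ and $v$ if necessary, we had $\bar u\in R(a)$.
We also had either $\bar v\in R(a)$, or $v$ failed.
To see this, note that $b\in R(a)$ and $\bar b\in R(v)$ together imply
$\bar v\in R(a)$, by contraposition. So if neither alternative held, then
$R(a)\cup R(v)$ would contain no complementary pair, and would be closed under
both the old and the new arcs.

As long as the bounds in Lemma \ref{L_ordinary}(b) hold, at most $2\log^4n$ of
the $4\binom n2$ clauses have this form. With high probability these bounds
hold for $G_{t_{J-1}}$, and hence for all of its subformulas.
The expected number of clauses added is at most $n$.
The probability that some decision literal becomes failed during its cascade is
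therefore $o(1)+O(n^{-1}\log^4n)$, and the claim follows.

\smallskip\noindent{\it Counting the tosses.}
Condition on $(H_t)$, and fix $1\le j<J$. In this step, reachability and the
word ``ordinary'' refer to $G_{t_j}$. Put
\[
\ell_j=\frac{(1+\delta)L}{I(\lambda_j)},\qquad
N_j=\Big\lfloor\frac{2(1-2\delta)\delta\vartheta}{\ell_j}\Big\rfloor .
\]
Note that $N_j\to\infty$. Consider the decision literals $a_s$, with
$t_{j-1}<s\le t_j$, whose variables are ordinary. Each is chosen by a coin toss.
Given the earlier tosses, $|R(a_s)|$ lies in $[0,\ell_j]$ and has mean at most
$\ell_j/2$. By the Azuma--Hoeffding inequality, with high probability, the sum
of $|R(a_s)|$ over the first $N_j$ such decisions (or over all, if there are
fewer) is at most
\[
(1+\delta)N_j\ell_j/2\le(1-\delta)\delta\vartheta .
\]

At least $\delta\vartheta-1$ literals are set in steps $t_{j-1}<s\le t_j$, and
each is reachable from its decision literal. Decisions on variables that are
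not ordinary account for $o(\vartheta)$ of them, by Lemma \ref{L_ordinary}(a).
At most one cascade is carried over from before these steps. If its variable is
ordinary, it accounts for at most $\ell_j=o(\vartheta)$ literals.
Hence these steps contain more than $N_j$ tosses.

Altogether, with high probability, the number of tosses is at least
\[
\sum_{j=1}^{J-1}N_j=(1-o(1))\,\frac{1-2\delta}{1+\delta}\,
\frac{2\vartheta}{L}\sum_{j=1}^{J-1}\delta\,I((j\delta)^{k-2}).
\]
The last sum tends to $\kappa$ as $J\to\infty$. For $J$ and then $n$ large, the
total exceeds $d=1+(2\kappa-\eps)\vartheta/L$.

By Markov's inequality, with high probability $F$ and $(H_t')$ are such that,
given them, at least $d$ tosses are made with probability at least $1/2$.
Given $F$ and $(H_t')$, different outcomes of the tosses lead to different
leaves. A leaf reached after $d$ or more tosses thus has probability at most
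$2^{-d}$. So there are at least $2^{d-1}$ leaves, which proves
Theorem \ref{T_sharp}(ii).

\section{Proof of Theorem \ref{T_order}}
\label{S_order}

Let $d$ be the depth of the lookahead tree. By Appendix \ref{A_convert},
$T(F)\le(2n+2)2^d$. Since $\vartheta\ge\log^2n$, we have
$\vartheta/L\ge\log n$, and the upper bound follows from
Theorem \ref{T_sharp}(i).

For the lower bound we use the following estimate, proved in
Appendix \ref{A_expand}.

\begin{lem}\label{L_expand}
There is a constant $c=c(k)>0$ such that, with high probability, every set of
$s$ distinct clauses of $F$, with $1\le s\le c\vartheta$, involves more than
$(1+1/L)s$ variables.
\end{lem}

We also use Tarsi's lemma \cite{AL86}, which states that a minimally
unsatisfiable CNF has more clauses than variables.

Suppose that the conclusion of Lemma \ref{L_expand} holds, and consider any
resolution refutation of $F$. For a clause $C$ in it, let $\nu(C)$ be the least
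number of clauses of $F$ that together imply $C$.
Clauses of $F$ have $\nu\le1$, and the value of $\nu$ at a resolvent is at most
the sum of its values at the premises.
By Tarsi's lemma and Lemma \ref{L_expand}, the empty clause has
$\nu>c\vartheta$. The first clause $C$ with $\nu(C)>c\vartheta/2$ therefore has
$s=\nu(C)\le c\vartheta$.

Take $s$ clauses of $F$ that imply $C$, and assign the variables of $C$ so as to
falsify it. By the minimality of $s$, what remains of these clauses is a
minimally unsatisfiable CNF with $s$ clauses. It has more than $(1+1/L)s-|C|$
variables, so Tarsi's lemma gives $|C|>s/L$. Thus the width $w$ of $F$ satisfies
\begin{equation}\label{E_width}
w\ge c\vartheta/(2L).
\end{equation}
This argument needs only \eqref{E_p}.
Finally, Ben-Sasson and Wigderson \cite{BW01} show that every unsatisfiable
$k$-CNF of width $w$ has $T(F)\ge2^{w-k}$. This completes the proof.

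\appendix

\section{Technical results}

\subsection{From search trees to refutations}\label{A_convert}

We recall the standard conversion. Suppose that a search tree has depth $d$ and
$N$ leaves, all of them conflicts. At each node, let $D$ be the disjunction of
the negations of the decision literals above it. We derive a subclause of $D$,
starting from the leaves. At the root this is the empty clause.

At a leaf, start from the falsified clause. Resolve away the negations of the
propagated literals, in reverse order, using the clauses that forced them.
This derivation is tree-like, has at most $2n+1$ clauses, and keeps at most
three in memory.
At an internal node, derive the clauses of the two children in turn, and
resolve them on the branching variable. If one of them does not contain this
variable, use that clause instead.
The resulting refutation has size at most $(2n+2)N$ and clause space at most
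$d+3$.

For the width, we treat a leaf in the forward order instead.
For each propagated literal $b$, derive a subclause of $D\vee b$, by resolving
the clause that forced $b$ with the clauses derived before.
Then do the same with the falsified clause, stopping whenever a subclause of $D$
appears. Every clause used is contained in the union of $D$ and one clause of
$F$. Hence the width is at most $d+k$.

\subsection{Width, space and polynomial size}\label{A_cor}

\begin{proof}[Proof of Corollary \ref{C_main}]
The upper bounds in (i) follow from Theorem \ref{T_sharp}(i) and
Appendix \ref{A_convert}. The lower bound on the width is \eqref{E_width}.
The clause space of an unsatisfiable $k$-CNF of width $w$ is at least $w-k$, by
a theorem of Atserias and Dalmau \cite{AD08}. This proves (i).

If $m=\Omega(m_*)$, then $F$ contains a formula as in \eqref{E_p} with
$\vartheta=\Theta(\log^2n)$, for which $\vartheta/L=O(\log n)$.
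The depth bound in Section \ref{S_upper} holds for any $k$-CNF containing this
one, so the lookahead tree has polynomial size.
If $m\ll m_*$, then $\vartheta\gg\log^2n$. Hence $\vartheta/L\gg\log n$, and
Theorem \ref{T_order} applies.
\end{proof}

\subsection{Cascades in a subcritical 2-CNF}\label{A_ordinary}

\begin{proof}[Proof of Lemma \ref{L_ordinary}]
For each variable $z$, run a search with the two roots $z$ and $\bar z$.
To process a literal $a$, consider each variable $y$ not yet met.
Examine the clause $\bar a\vee y$, and, if it is absent, the clause
$\bar a\vee\bar y$. If one is present, the corresponding literal of $y$ is
found, and we call that clause a {\it tree clause}.
Let $Q_z$ be the set of literals found, including the roots.

No clause is examined twice, and the number of literals found in each step is
dominated by a Poisson variable with mean $2n\mu\le\lambda$.
If $|Q_z|>s$, then the first $s$ steps find at least $s-1$ literals.
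If $X$ is Poisson with mean $\lambda s$, it follows that
\begin{equation}\label{E_tail}
\P(|Q_z|>s)\le\P(X\ge s-1)\le\lambda^{s-1}\E\lambda^{-X}
=\lambda^{-1}e^{-sI(\lambda)} .
\end{equation}
In particular, with high probability, $\max_z|Q_z|=O(\log n)$.

Call a clause of $G$ {\it surplus for $z$} if both of its variables occur in
$Q_z$, and it is not a tree clause. Given the search, each candidate is either
known to be absent or has not been examined. The expected number of surplus
clauses for $z$ is thus at most $2\mu\E|Q_z|^2=O(1/n)$.
Let $Y$ consist of all variables that have a surplus clause, and all variables
that occur in one. Then $\E|Y|=O(1)$, so $|Y|\le\log\log n$ with high
probability.

An arc that starts in $Q_z$ comes from a tree clause or a surplus clause.
In the first case it follows the tree and stays in $Q_z$. (The other arc of a
tree clause starts at the negation of a literal of $Q_z$ that is not a root,
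and this negation is not in $Q_z$.)
In the second case it ends at a literal of some $y\in Y$, which is a root of
$Q_y$. Hence, for every $z$,
\begin{equation}\label{E_reach}
R(z)\cup R(\bar z)\subseteq Q_z\cup\bigcup_{y\in Y}Q_y .
\end{equation}
Moreover, if $z\notin Y$, then $R(z)$ and $R(\bar z)$ are the two trees of the
search. They partition $Q_z$, and neither contains a complementary pair.
Together with \eqref{E_reach}, this proves (b).

Let $\ell=(1+\delta)L/I(\lambda)$. A variable $z$ that is not ordinary has
$z\in Y$ or $|Q_z|>\ell$. By \eqref{E_reach}, the number of literals in (a) is
at most
\[
\sum_{y\in Y}|Q_y|+\sum_z|Q_z|\,\1_{|Q_z|>\ell}.
\]
With high probability the first sum is $O(\log n\log\log n)$, which is
$o(\vartheta)$ by \eqref{E_p}. By \eqref{E_tail}, the second has expectation
\[
O(n\ell e^{-\ell I(\lambda)})=O(\vartheta Le^{-\delta L})=o(\vartheta),
\]
since $L\to\infty$. Markov's inequality gives (a).
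\end{proof}

\subsection{Expansion}\label{A_expand}

\begin{proof}[Proof of Lemma \ref{L_expand}]
Let $1\le s\le\vartheta$ and $v=\lfloor(1+1/L)s\rfloor$. We may assume that
$L\ge2$, so that $s\le v\le2s$. By \eqref{E_p}, the probability that some $v$
variables contain $s$ distinct clauses of $F$ is at most
\begin{align*}
\binom nv\binom{2^k\binom vk}{s}p^s
&\le\Big[\Big(\frac{en}s\Big)^{1+1/L}
\frac{C_1s^{k-1}}{n\vartheta^{k-2}}\Big]^s\\
&\le\Big[C_2\Big(\frac s\vartheta\Big)^{k-2-1/L}\Big]^s
\le\Big[C_2\sqrt{s/\vartheta}\,\Big]^s ,
\end{align*}
where $C_1,C_2\ge1$ depend only on $k$. In the second step we have used
$(n/s)^{1/L}=e(\vartheta/s)^{1/L}$.
Take $c=1/(4C_2^2)$. For $s\le c\vartheta$ the bound is at most $2^{-s}$, and
for each fixed $s$ it tends to $0$, since $\vartheta\to\infty$.
By dominated convergence, its sum over $1\le s\le c\vartheta$ tends to $0$.
\end{proof}

\end{document}
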